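\documentclass[12pt]{amsart}

\usepackage{amsthm}
\usepackage{amsmath, amssymb}
\usepackage{tikz}
\swapnumbers

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{Claim}{Claim}

\begin{document}

\title{Bridge numbers and epimorphisms of knot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the groups of knots with at most four bridges map onto the groups of hyperbolic knots with arbitrarily large meridional rank. Thus neither bridge number nor meridional rank is monotone under epimorphisms, and the inequality proposed by Simon in Problem 1.12(A) of Kirby's list fails by an arbitrarily large amount. We also show that the monotonicity of bridge number under degree one maps is equivalent to the meridional rank conjecture.
\end{abstract}

\maketitle

\section{Introduction}
\label{introsect}

When the group of a knot $K$ maps onto the group of a knot $L$, one expects $L$ to be the simpler knot. Simon~\cite[Problem 1.12]{kirby} proposed several ways to make this precise. Agol and Liu~\cite{al} proved his conjecture that each knot group maps onto only finitely many knot groups, and S\'anchez-Peralta~\cite{sp} recently showed that the genus of $L$ is at most that of $K$.

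Part (A) of Simon's problem compares the numbers of meridians needed to generate the two groups. It was posed as a strict inequality, and equality occurs already for two-bridge torus knots~\cite{hm}. This leaves the question of whether an epimorphism can increase the number of meridians, along with the same question for bridge number. Boileau, Boyer, Reid and Wang~\cite{bbrw} showed that it cannot when $K$ has two bridges: in that case $L$ is trivial or has two bridges as well. As far as we know, both questions have remained open in general. We answer them as follows:

\begin{Thm}
\label{mainthm}
For every $k \geq 2$ there are knots $K_k$ and $L_k$ in $S^3$ such that the group of $K_k$ maps onto the group of $L_k$, the bridge number of $K_k$ is at most four, and the meridional rank of $L_k$ is at least $2k-1$. Moreover, $L_k$ is a hyperbolic fibered knot with tunnel number one.
\end{Thm}

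The \textit{group} $G_K$ of a knot $K$ is the fundamental group of its exterior $E(K)$. The \textit{bridge number} $b(K)$ is the smallest number of local maxima of a height function on a knot isotopic to $K$. The \textit{meridional rank} $\mu(K)$ is the smallest number of meridians that generate $G_K$. The meridians at the maxima always generate, so $\mu(K) \leq b(K)$. Theorem~\ref{mainthm} therefore gives
$$\mu(K_k) \leq b(K_k) \leq 4, \qquad 2k-1 \leq \mu(L_k) \leq b(L_k).$$
In particular, neither invariant of $L$ is bounded by any function of the same invariant of $K$. We do not know whether four can be replaced by three.

The epimorphisms in Theorem~\ref{mainthm} send a meridian to a normal generator that is not a meridian. Such normal generators were found by Tsau~\cite{tsau} and by Silver, Whitten and Williams~\cite{sww}, and Cha and Suzuki~\cite{cs} used them to construct pairs of knot groups that are related by an epimorphism but not by a meridional one. The link between normal generators and epimorphisms is the theorem of Gonz\'alez-Acu\~na~\cite{ga} and D.~Johnson~\cite{dj} that a group generated by finitely many conjugates of one element is a quotient of a knot group. We will need a version of this theorem that controls the bridge number:

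\begin{Lem}
\label{quotientlem}
If a group $G$ is generated by $r$ conjugates of an element $x$ then there is a knot $K$ with $b(K) \leq r+1$ and an epimorphism $G_K \rightarrow G$ that takes a meridian to $x$.
\end{Lem}

We prove this in Section~\ref{platsect}. In Section~\ref{torussect} we construct knots $L_k$ of large meridional rank whose groups are generated by three conjugate elements, and in Section~\ref{hypsect} we check that they are hyperbolic.

The construction has a parallel in J.~Johnson's paper~\cite{jj} on Seifert fibered spaces. There, a Heegaard surface is spun around a vertical torus. This changes a slope, and with it the isotopy class of the surface, but it only multiplies one generator of the fundamental group by a power of an element that the other generators already produce. Here we spin a knot in a thickened Heegaard torus of $S^3$ around a vertical annulus. The slopes of the meridian disks of the two solid tori change relative to the knot and the meridional rank grows, while the subgroup generated by three conjugates of a core absorbs all of the spinning. Twisting along an annulus was also used to produce large bridge numbers by Baker, Gordon and Luecke~\cite{bgl}.

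In Section~\ref{degsect} we consider epimorphisms that preserve meridians. These cannot increase meridional rank, so they would not increase bridge number if the \textit{meridional rank conjecture} of Cappell and Shaneson~\cite[Problem 1.11]{kirby}, that $b(K) = \mu(K)$ for every knot, were true. We do not settle that conjecture, but we show that the implication can be reversed:

\begin{Thm}
\label{equivthm}
The following statements about knots in $S^3$ are equivalent.
\begin{enumerate}
\item Every knot $L$ satisfies $b(L) = \mu(L)$.
\item If an epimorphism $G_K \rightarrow G_L$ takes a meridian to a meridian then $b(K) \geq b(L)$.
\item If there is a proper degree one map $E(K) \rightarrow E(L)$ then $b(K) \geq b(L)$.
\end{enumerate}
\end{Thm}

\section{Colored plats}
\label{platsect}

We will use the following convention for Wirtinger presentations. The generator of an oriented arc is a loop, based above the diagram, that passes under the arc from its right to its left. Loops are composed from left to right. If the over-arc at a crossing has generator $o$ and the under-arcs on its right and left have generators $a_R$ and $a_L$ then
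\begin{equation}
\label{wirteq}
a_R = o\, a_L\, o^{-1}.
\end{equation}

Fix a group $G$ and an element $x \in G$. A \textit{color} is a left coset together with a sign, $p = (g\langle x \rangle, \epsilon)$ where $\epsilon = \pm 1$. Its \textit{value} is the element $[p] = g x^\epsilon g^{-1}$, and $\bar p$ will denote the color with the same coset and the opposite sign. The group $G$ acts on colors by left multiplication, and $[hp] = h[p]h^{-1}$. Note that $[p]$ fixes both $p$ and $\bar p$. (The values alone would be enough for Lemma~\ref{quotientlem}. We keep the cosets in order to follow longitudes in Section~\ref{degsect}, as in Eisermann's work~\cite{eis}.)

A braid diagram, read from top to bottom, carries a list of colors to another list. The generator $\sigma_i$ and its inverse change the entries in positions $i$ and $i+1$ by the mutually inverse rules
$$(p,q) \mapsto ([p]q,\, p), \qquad (p,q) \mapsto (q,\, [q]^{-1}p).$$
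In each case the strand that passes over keeps its color. Orient the strands with positive colors down and those with negative colors up, and assign $gxg^{-1}$ to each arc with coset $g \langle x \rangle$. The two rules imply that this assignment satisfies~(\ref{wirteq}) at every crossing.

The \textit{plat closure} of a braid with $2n$ strands is the link that results from joining positions $2i-1$ and $2i$, for each $i$, at the top and at the bottom. It has a height function with $n$ maxima.

A \textit{pair} in a list of colors consists of two adjacent entries $(\bar p, p)$ with $p$ positive. We will call a pair \textit{spare} if the values of the remaining entries generate $G$. The next Lemma is a form of a familiar device from the study of braid actions, used for example in the argument of Conway and Parker (see the Appendix of~\cite{fv}).

\begin{Lem}
\label{sparelem}
Given a spare pair in a list and any positive color $q'$, there is a pure braid that replaces this pair with $(\bar q', q')$ and leaves the other entries unchanged.
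\end{Lem}

\begin{proof}
Let $(\bar q, q)$ be the pair and suppose an entry $p$ lies immediately to its left. Passing $p$ under both strands of the pair, or over both of them, has the effect
$$(p, \bar q, q) \mapsto (\bar q, q, p) \qquad \text{or} \qquad (p, \bar q, q) \mapsto ([p]\bar q, [p]q, p),$$
respectively. The first formula holds because $[\bar q] = [q]^{-1}$. Using the first move and its inverse, we can slide the pair to any place in the list without changing any colors. Thus for any other entry $p$, we can slide the pair next to $p$, apply the second move or its inverse, then slide the pair back to where it started. This is a pure braid that multiplies the pair by $[p]^{\pm 1}$ and fixes the rest of the list. The values $[p]$ generate $G$, which acts transitively on the positive colors, so some product of these braids takes $q$ to $q'$.
\end{proof}

\begin{Lem}
\label{knotlem}
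Let $\tau$ be a list made up of $n$ pairs, at least one of which is spare. Assume some braid carries $\tau$ to a list $\tau'$ with the same sign and the same value as $\tau$ in each position. Then there is a braid carrying $\tau$ to $\tau'$ whose plat closure is a knot $K$. The colors on this braid define an epimorphism $G_K \rightarrow G$.
\end{Lem}

\begin{proof}
Choose a spare pair and let $(\bar p, p)$ be any other pair in $\tau$. By Lemma~\ref{sparelem} and its proof, there is a braid $\gamma$ that turns the spare pair into a copy of $(\bar p, p)$ and slides it next to the original. The four entries $(\bar p, p, \bar p, p)$ have the same coset and their values fix this coset, so a braid on these four strands merely permutes the entries. Let $\delta$ be such a braid that exchanges the two positive entries and returns the negative ones to their positions. Then $\delta$ fixes the list, so $\gamma \delta \gamma^{-1}$ carries $\tau$ to itself. Its permutation is the transposition of the positive entries of the two pairs. The same construction transposes the negative entries.

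These transpositions generate the group of all permutations that preserve the parity of each position. Thus every such permutation comes from a braid that fixes $\tau$. The given braid from $\tau$ to $\tau'$ preserves parity because it preserves signs. By preceding it with a suitable braid that fixes $\tau$, we find a braid from $\tau$ to $\tau'$ whose permutation fixes the odd positions and is a single $n$-cycle on the even positions. Its plat closure $K$ is connected.

The two strands that are joined at each maximum or minimum of $K$ have opposite signs and inverse values. Thus the orientations of the strands fit together, and the two strands are assigned the same element of $G$. The assignment satisfies all the Wirtinger relations of $K$, so it defines a homomorphism $G_K \rightarrow G$. The image contains the values of $\tau$, which generate $G$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{quotientlem}]
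Write the generators as $g_i x g_i^{-1}$ and define $p_i = (g_i \langle x \rangle, 1)$ for $1 \leq i \leq r$. Let $p_0$ be any positive color. In the list $\tau = (\bar p_0, p_0, \bar p_1, p_1, \dots, \bar p_r, p_r)$ the first pair is spare. Lemma~\ref{knotlem}, with $\tau' = \tau$, produces a knot with $r+1$ maxima and an epimorphism that takes its Wirtinger generators to conjugates of $x$. Because the map is onto, some conjugate of a Wirtinger generator is taken to $x$ itself.
\end{proof}

\section{Knots in a thickened torus}
\label{torussect}

Let $T$ be the torus formed by identifying opposite sides of the square $[-4,4] \times [-4,4]$. Draw a straight arc from $(-4,0)$ to $(0,4)$, followed by the polygonal arc with vertices
$$(0,-4), \quad (0,3), \quad (-3,3), \quad (-3,0), \quad (4,0).$$
These form an oriented closed curve in $T$ with three double points. Let the straight arc pass over at $(-3,1)$ and under at $(-1,3)$, and let the horizontal segment pass over at $(0,0)$, as in Figure~\ref{torusfig}. This is the diagram of a knot $P \subset T \times [0,1]$, viewed from $T \times \{1\}$.

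\begin{figure}[htb]
\begin{center}
\begin{tikzpicture}[scale=0.65]
\draw[dashed] (-4,-4) rectangle (4,4);
\draw[very thick,->] (-4,0) -- (-2,2);
\draw[very thick] (-2,2) -- (-1.22,2.78);
\draw[very thick,->] (-0.78,3.22) -- (0,4);
\draw[very thick,->] (0,-4) -- (0,-2);
\draw[very thick] (0,-2) -- (0,-0.25);
\draw[very thick] (0,0.25) -- (0,3) -- (-3,3) -- (-3,1.32);
\draw[very thick,->] (-3,0.68) -- (-3,0) -- (4,0);
\node at (-1.5,1.6) {$m_1$};
\node at (0.55,3.55) {$m_2$};
\node at (0.7,-2.2) {$m_3$};
\node at (0.7,1.6) {$m_4$};
\node at (2.3,-0.5) {$m_5$};
\fill (-4,-4) circle (0.12);
\draw[->] (-4,-4.5) -- (-2,-4.5) node[right] {$u$};
\draw[->] (-4.5,-4) -- (-4.5,-2) node[above] {$v$};
\end{tikzpicture}
\caption{The knot $P$ in the thickened torus.}
\label{torusfig}
\end{center}
\end{figure}

Let $Z$ be the complement of $P$ in $T \times [0,1]$, with base point the corner of the square in $T \times \{1\}$. Let $u$ and $v$ be the loops in $T \times \{1\}$ that follow the horizontal and vertical sides in the positive directions. Let $m_1, \dots, m_5$ be the generators of the five arcs in the square, numbered in order along $P$ starting from $(-4,0)$.

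The preimage of $Z$ in $\mathbf{R}^2 \times [0,1]$ is the complement of a doubly periodic link, and its fundamental group has the Wirtinger presentation of the lifted diagram. The group $\pi_1(Z)$ is the semidirect product of this group with $\pi_1(T \times \{1\})$, where conjugation by $u$ or $v$ translates an arc to the next square on the right or above. Thus $\pi_1(Z)$ is generated by $u, v, m_1, \dots, m_5$, with the defining relations
\begin{gather}
\label{crosseq}
m_2 = m_4 m_1 m_4^{-1}, \qquad m_3 = m_5 m_4 m_5^{-1}, \qquad m_5 = m_1 m_4 m_1^{-1}, \\
\label{sideeq}
uv = vu, \qquad m_5 = u m_1 u^{-1}, \qquad m_2 = v m_3 v^{-1}.
\end{gather}
We will write $m = m_1$. Solving in turn for $m_5$, $m_4$, $m_3$ and $m_2$ shows that $u$, $v$ and $m$ generate $\pi_1(Z)$.

Let $u'$ and $v'$ be the loops that follow the same two sides in $T \times \{0\}$, joined to the base point by the vertical arc at the corner. Each passes under the diagram once, so
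$$u' = m_3^{-1} u, \qquad v' = m v.$$
Let $z = u'v'$. The relations above give
\begin{equation}
\label{zfirsteq}
z = m_3^{-1} m_5\, uv = m_5 m_4^{-1}\, uv = m_5 m^{-1} m_5^{-1} m\, uv.
\end{equation}
Substituting $m_5 = umu^{-1}$, we find
\begin{equation}
\label{zeq}
z = u \cdot (m u^{-1} m^{-1}) \cdot u \cdot (m^{-1} u^{-1} m) \cdot uv.
\end{equation}

We will say that a simple closed curve in $T$ has \textit{slope} $(i,j)$ if it represents $u^i v^j$. For $k \geq 1$, glue a solid torus to $T \times \{1\}$ so that its meridian has slope $(2k+1,2k-1)$, and glue a solid torus to $T \times \{0\}$ so that its meridian has slope $(k,k-1)$. Because
$$(2k-1)k - (2k+1)(k-1) = 1,$$
the resulting manifold is $S^3$. Define $L_k$ to be the image of $P$. Its group is the quotient of $\pi_1(Z)$ by the two relations
\begin{equation}
\label{filleq}
u^{2k+1} v^{2k-1} = 1, \qquad (u')^k (v')^{k-1} = 1.
\end{equation}

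A Dehn twist of $T$ along a curve of slope $(1,1)$ takes the two slopes for $k$ to the two slopes for $k+1$. We can thus think of $L_k$ as the result of holding the solid tori fixed and spinning $L_1$ around a vertical annulus $k-1$ times. The element $z$ is the lower boundary of this annulus.

\begin{Lem}
\label{threelem}
The group of $L_k$ is generated by three conjugate elements.
\end{Lem}

\begin{proof}
The image of $\pi_1(T \times \{1\})$ in $G_{L_k}$ is generated by a core $x$ of the upper solid torus, which we orient so that
$$u = x^{2k-1}, \qquad v = x^{-2k-1}.$$
Let $H$ be the subgroup generated by $x$, $mxm^{-1}$ and $m^{-1}xm$. Each of the five factors in~(\ref{zeq}) is a power of one of these elements, so $z \in H$. The elements $u'$ and $v'$ commute, so the second relation in~(\ref{filleq}) implies
\begin{equation}
\label{spineq}
z^k = v' = mv.
\end{equation}
Thus $m = z^k v^{-1}$ is in $H$, no matter how large $k$ is. Since $H$ contains $u$, $v$ and $m$, it is the whole group.
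\end{proof}

To bound the meridional rank we use the standard method of sending meridians to transpositions (see~\cite{bbk}, for example).

\begin{Lem}
\label{ranklem}
For $k \geq 2$, the meridional rank of $L_k$ is at least $2k-1$.
\end{Lem}

\begin{proof}
Let $c$ be the permutation $i \mapsto i+1$ of $\mathbf{Z}/2k\mathbf{Z}$, and compose permutations as functions. Consider the assignment
$$u, v \mapsto c, \qquad m_1, m_3 \mapsto (0\ 1), \qquad m_2, m_5 \mapsto (1\ 2), \qquad m_4 \mapsto (0\ 2).$$
Each relation in~(\ref{crosseq}) holds because conjugating one of these three transpositions by a second gives the third. The relations in~(\ref{sideeq}) hold because $c\,(0\ 1)\,c^{-1} = (1\ 2)$. The first relation in~(\ref{filleq}) becomes $c^{4k} = 1$, which is true. Both $u'$ and $v'$ are sent to $(0\ 1)\,c$, which fixes $0$ and permutes the other $2k-1$ points cyclically. Since $k + (k-1) = 2k-1$, the second relation in~(\ref{filleq}) holds as well.

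We have defined a transitive action of $G_{L_k}$ on $2k$ points in which every meridian acts as a transposition. Given meridians that generate the group, form a graph on these points with one edge for each of the corresponding transpositions. The action is transitive, so the graph is connected and has at least $2k-1$ edges.
\end{proof}

\section{Hyperbolic knots}
\label{hypsect}

It remains to determine the geometric type of $L_k$. We will do this by computing its Alexander polynomial. Throughout this section, let $d = 2k-1$.

\begin{Lem}
\label{fiberlem}
The knot $L_k$ is fibered and its Alexander polynomial is
$$\Delta(t) = 2 + \sum_{i=-d}^{d} (-t)^i.$$
\end{Lem}

\begin{proof}
We will first reduce the presentation of $G_{L_k}$ to one relation. Assume the relations in~(\ref{crosseq}) and the first two in~(\ref{sideeq}). These imply~(\ref{zfirsteq}), along with $m_1 m_2^{-1} = m_5 m_4^{-1}$, so
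$$u'v' = m_1 m_2^{-1}\, uv, \qquad v'u' = m_1 (v m_3 v^{-1})^{-1}\, uv.$$
The last relation in~(\ref{sideeq}) is therefore equivalent to $u'v' = v'u'$. This and the second relation in~(\ref{filleq}) are together equivalent to the single relation $v' = (u'v')^k$, which forces both $u'$ and $v'$ to be powers of $z$. The other relations eliminate $m_2, \dots, m_5$ and replace $u$ and $v$ with powers of $x$. Thus $G_{L_k}$ has a presentation with generators $x$, $m$ and the one relation~(\ref{spineq}).

Define $y_i = x^i (m x^{-1}) x^{-i}$. Then $m = y_0 x$, $m_5 = y_d x$ and $uv = x^{-2}$, so~(\ref{zfirsteq}) becomes
$$z = y_d\, y_0^{-1}\, y_{d-1}^{-1}\, y_{-1}\, x^{-2}.$$
Since $mv = y_0 x^{-2k}$, the relation~(\ref{spineq}) reads
\begin{equation}
\label{magnuseq}
y_0 = \prod_{j=0}^{k-1} \left( y_{d-2j}\, y_{-2j}^{-1}\, y_{d-1-2j}^{-1}\, y_{-1-2j} \right).
\end{equation}
The map to $\mathbf{Z}$ that sends $x$ to $1$ and $y_0$ to $0$ is the abelianization of the knot group. By the Reidemeister--Schreier method, the commutator subgroup is generated by the $y_i$, with defining relations given by shifting the indices in~(\ref{magnuseq}). Abelianizing these relations and writing $t^i$ for $y_i$ gives the stated polynomial.

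The largest and smallest indices in~(\ref{magnuseq}) are $d$ and $-d$, and each occurs exactly once. The shifted relations therefore express every $y_i$ in terms of $y_{-d}, \dots, y_{d-1}$. By Stallings' Theorem~\cite{stall}, a knot whose commutator subgroup is finitely generated is fibered.
\end{proof}

\begin{Lem}
\label{hyplem}
The knot $L_k$ is hyperbolic and has tunnel number one.
\end{Lem}

\begin{proof}
The knot is non-trivial because $\Delta \neq 1$. Follow the diagram of $P$ starting just before the undercrossing at $(-1,3)$. Each of the three crossings is met first as an undercrossing and later as an overcrossing. We can thus choose the $[0,1]$ coordinate on $P$ to increase until the last crossing has been passed, then decrease to its starting value. This function has one maximum and one minimum, so a level torus cuts $L_k$ into a boundary parallel arc in each of two solid tori. A knot with such a decomposition has tunnel number at most one.

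\begin{Claim}
No root of unity is a zero of $\Delta$.
\end{Claim}

\begin{proof}[Proof of Claim]
Otherwise there is a root of unity $\zeta$ such that $\sum_{i=-d}^d \zeta^i = -2$. Clearly $\zeta \neq 1$, and summing the series gives $|1 - \zeta^{2d+1}| = 2|1-\zeta|$. Thus $|1 - \zeta| \leq 1$, and the same holds for every Galois conjugate of $\zeta$. The norm of $1 - \zeta$ is a non-zero integer, so $|1-\zeta| = 1$ and $\zeta = e^{\pm \pi i/3}$. The sum is then $2 \sin((2d+1)\pi/6)$. For odd $d$ this is $2$ or $-1$, which is a contradiction.
\end{proof}

The zeros of the Alexander polynomial of a non-trivial torus knot are roots of unity, so $L_k$ is not a torus knot. Suppose $L_k$ is a satellite knot. Morimoto and Sakuma~\cite{ms} showed that a satellite knot with tunnel number one has a non-trivial torus knot $C$ as a companion. Let $w$ be the winding number. If $w$ were zero then the fundamental group of the companion torus would be a copy of $\mathbf{Z}^2$ in the commutator subgroup of $G_{L_k}$, which is free because $L_k$ is fibered. Thus $w \neq 0$. By Seifert's formula~\cite{seif}, $\Delta(t)$ is divisible by $\Delta_C(t^w)$, and this contradicts the Claim. A non-trivial knot that is neither a torus knot nor a satellite is hyperbolic by Thurston's Theorem~\cite{thur}.
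\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
By Lemma~\ref{threelem}, we can apply Lemma~\ref{quotientlem} to $G_{L_k}$ with $r = 3$. This gives a knot $K_k$ with $b(K_k) \leq 4$ and an epimorphism $G_{K_k} \rightarrow G_{L_k}$. Lemma~\ref{ranklem} shows that $\mu(L_k) \geq 2k-1$, and the remaining properties of $L_k$ are Lemmas~\ref{fiberlem} and~\ref{hyplem}.
\end{proof}

\section{Degree one maps}
\label{degsect}

To construct a degree one map we must control the image of a longitude as well as a meridian. D.~Johnson and Livingston~\cite{jl} determined which images are possible when there is no restriction on the knot. We will show that for a connected sum, the longitude can be built up one summand at a time using the same few spare pairs.

Recall how a longitude is read from a diagram. Start on an arc with generator $a$ and follow the knot. By~(\ref{wirteq}), each undercrossing conjugates the current generator by the generator of the over-arc or its inverse. After one circuit, the accumulated conjugating element lies in $\lambda \langle a \rangle$, where $\lambda$ is a null-homologous longitude in the peripheral subgroup containing $a$. The cosets on a colored diagram change by the same elements at the same crossings, so they record the image of $\lambda$.

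\begin{Lem}
\label{sumlem}
Let $J$ be a non-trivial oriented knot and let $J_n$ be the connected sum of $n$ copies of $J$. There is a knot $K$ with
$$b(K) \leq \mu(J_n) + b(J) - 1$$
and a proper degree one map $E(K) \rightarrow E(J_n)$.
\end{Lem}

\begin{proof}
Let $b = b(J) \geq 2$. By regarding one strand of a bridge presentation as the point at infinity in each level sphere, we can write $J$ as the plat closure of a braid with $2b$ strands whose first strand takes part in no crossings. Deleting this strand leaves a long knot diagram for $J$. It consists of a braid with $2b-1$ strands, in which the first position continues out of the top and the bottom of the diagram and the other positions are joined in adjacent pairs. Orient the long knot from top to bottom. After adding curls, we can assume that at each maximum and minimum the left strand points up.

Stack $n$ copies of this diagram to form a long knot diagram for $J_n$. Let $G$ be the group of $J_n$ and let $x$ be the generator of the top arc. Give this arc the coset $\langle x \rangle$, and give each later arc the coset $g\langle x \rangle$, where $g$ is the conjugating element accumulated on the way to that arc. The generator of the arc is then $gxg^{-1}$, so this colors each of the $n$ braids according to the rules of Section~\ref{platsect}. Let $q_0 = (\langle x \rangle, 1)$ and let $q_i$ be the color of the strand leaving the $i$th copy. This strand is the only one at its level, so its generator is $x$ and $[q_i] = x$. The last color is $q_n = (\lambda \langle x \rangle, 1)$, for $\lambda$ a null-homologous longitude of $J_n$. In summary, the $i$th braid carries $q_{i-1}$ followed by some $b-1$ pairs to $q_i$ followed by some $b-1$ pairs.

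Let $r = \mu(J_n)$ and choose $r$ meridians that generate $G$. After inverting some of them and conjugating the whole set, we can assume they are $x, [p_2], \dots, [p_r]$ for positive colors $p_2, \dots, p_r$. For $0 \leq i \leq n$, define
$$\tau_i = (\bar q_0,\ q_i,\ \underbrace{\bar q_0, q_0, \dots, \bar q_0, q_0}_{b-1 \text{ pairs}},\ \bar p_2, p_2, \dots, \bar p_r, p_r).$$
The $b-1$ pairs in the middle are spare, and remain so however their colors are changed. By Lemma~\ref{sparelem}, we can replace these pairs in $\tau_{i-1}$ with the pairs at the top of the $i$th braid. Apply that braid in positions $2$ through $2b$, then use Lemma~\ref{sparelem} again to restore the spare pairs. The result is $\tau_i$. Thus there is a braid that carries $\tau_0$ to $\tau_n$.

The list $\tau_0$ is made up of $r+b-1$ pairs and $\tau_n$ has the same signs and values. By Lemma~\ref{knotlem}, we can choose the braid so that its plat closure is a knot $K$, with an epimorphism $\phi : G_K \rightarrow G$. Then $b(K) \leq r+b-1$.

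The cosets agree at every maximum and minimum of $K$ except the first minimum. If we follow $K$ once around from this minimum then we leave with the coset $\langle x \rangle$ and return with $\lambda \langle x \rangle$. Thus $\phi$ takes the meridian at this point to $x$ and takes the corresponding longitude into $\lambda \langle x \rangle$. The image of a longitude lies in the commutator subgroup, so it is exactly $\lambda$.

It follows that on peripheral subgroups, $\phi$ is induced by a homeomorphism $\partial E(K) \rightarrow \partial E(J_n)$. Knot exteriors are aspherical, so this homeomorphism extends to a map $E(K) \rightarrow E(J_n)$ that induces $\phi$. Its degree equals the degree on the boundary, which is $\pm 1$. If the degree is $-1$, replace $K$ with its mirror image.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{equivthm}]
An epimorphism as in (2) takes every meridian to a meridian. If (1) holds then $b(K) \geq \mu(K) \geq \mu(L) = b(L)$, so (1) implies (2).

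Assume (2) and consider a proper degree one map $E(K) \rightarrow E(L)$. We can assume $L$ is non-trivial. The map is onto on fundamental groups, and it has degree one on the boundary so it induces an isomorphism of peripheral subgroups. The image of a meridian is therefore a slope in $\partial E(L)$ that normally generates $G_L$, and surgery along this slope gives a simply connected manifold. Kronheimer and Mrowka~\cite{km} proved that on a non-trivial knot, the meridian is the only slope with this property. Thus (2) applies, and (2) implies (3).

Finally, assume (1) fails, so there is a knot $J$ with $\mu(J) < b(J)$. The group of $J_n$ is an amalgam of $n$ copies of $G_J$ along a common meridian, and each copy has a generating set of $\mu(J)$ meridians that includes the common one. By this and Schubert's formula~\cite{schub} for the bridge number of a connected sum,
$$\mu(J_n) \leq n(\mu(J) - 1) + 1, \qquad b(J_n) = n(b(J)-1) + 1.$$
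The knot $K$ given by Lemma~\ref{sumlem} then satisfies $b(J_n) - b(K) \geq n - b(J) + 1$. This is positive for $n \geq b(J)$, so (3) fails.
\end{proof}

\end{document}
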